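\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{LM}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\newcommand{\OO}{\mathfrak{O}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\Delta}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\re}{\operatorname{Re}}

\title{Essential Whittaker functions for pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
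\maketitle

\begin{abstract}
Let $\pi$ be a generic representation of $GL(n,F)$, with $F$ a nonarchimedean local field. We attach a newform of $\pi$ to every Bernstein component of $GL(n-1,F)$, and we compute the dimension of the corresponding oldforms of each level in terms of Rankin--Selberg conductors of pairs. We also give a closed formula for test vectors for all generic pairs on $GL(n,F)\times GL(m,F)$ with $m<n$, with no condition on ramification.
\end{abstract}

\noindent 2020 Mathematics Subject Classification: 22E50, 11F70.

\section*{Introduction}

Throughout, $F$ is a nonarchimedean local field with integers $\OO$, prime ideal $\PP=\varpi\OO$ and residue field of order $q$, and $\theta$ is a character of $F$ of conductor $\OO$. We put $G_n=GL(n,F)$ and $K_n=GL(n,\OO)$, and regard $\theta$ as a character of the upper unitriangular group $N_n$ in the usual way. We write $v(g)$ for the valuation of $\det g$, and $\nu=q^{-v}$. For $m<n$ the group $G_m$ sits in the upper left corner of $G_n$. Finally $U_n(\PP^\ell)$ is the group of matrices $\left(\begin{smallmatrix}I_{n-1}&u\\&1\end{smallmatrix}\right)$ where $u$ has entries in $\PP^\ell$.

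Let $\pi$ be a generic representation of $G_n$, with Whittaker model $W(\pi,\theta)$ and conductor $a(\pi)$. The theory of its essential vector, which begins with \cite{C}, consists of three statements.
\begin{itemize}
\item One $K_{n-1}$-fixed vector $W_\pi^{ess}$ computes $L(\pi,\pi',s)$, through the Rankin--Selberg integral $I(W,W',s)$, for all unramified representations $\pi'$ of $G_{n-1}$ at once (\cite{JPS}, \cite{J}, \cite{M}).
\item The vectors fixed by $K_{n-1}$, $U_n(\OO)$ and ${}^tU_n(\PP^\ell)$ are obtained from $W_\pi^{ess}$ by Hecke operators. They form a space of dimension $\binom{\ell-a(\pi)+n-1}{n-1}$ if $\ell\geq a(\pi)$, and $0$ otherwise (\cite{JPS}, \cite{R}).
\item The restriction of $W_\pi^{ess}$ to $G_{n-1}$ is given by a closed formula (\cite{M}, \cite{Mi}).
\end{itemize}
This theory is tied to unramified twists, since $W_\pi^{ess}$ pairs to zero with every ramified generic $\pi'$. Our purpose is to extend it to ramified $\pi'$. The role of $a(\pi)$ is then taken by the conductor $a(\pi,\pi')$ of the pair, the exponent of $q^{-s}$ in $\epsilon(\pi,\pi',\theta,s)$.

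Some notation is needed to state the results. Let $\rho=(\rho_1,\dots,\rho_k)$ be a sequence of unitary cuspidal representations of groups $G_{m_i}$. We assume that two of them are equal as soon as they are unramified twists of each other. Put $m=\sum m_i$. Let $k_i$ be the number of $j$ with $\rho_j=\rho_i$, and $t_i$ the number of unramified characters fixing $\rho_i$. For $z\in(\C^*)^k$ we set
$$\rho_i(z)=z_i^{v}\otimes\rho_i,\qquad \tau(z)=\rho_1(z)\times\dots\times\rho_k(z),\qquad x_i=z_i^{t_i},$$
and $\tau=\tau(1)$. The Bernstein centre of the component of $\tau$ is the ring $Z$ of Laurent polynomials in the $x_i$ which are symmetric in $x_i$ and $x_j$ whenever $\rho_i=\rho_j$. Let $Z^+\subset Z$ be the subring of polynomials.

Bushnell and Kutzko attach to this component a type $(J,\lambda)$, which generalises the trivial character of the Iwahori subgroup. Schneider and Zink attach to it an irreducible representation $\sigma$ of $K_m$, which generalises the trivial representation (see Section \ref{types}). In Section \ref{spherical} we define a $\sigma^\vee$-valued Whittaker function $W^0(z)$, which generalises the normalised spherical function.

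Suppose that $m=n-1$. Let $V(\pi,\sigma)$ be the space of vectors of $W(\pi,\theta)\otimes\sigma$ fixed by $K_{n-1}$ and by $U_n(\OO)$. For $\ell\geq0$, let $V(\pi,\sigma,\ell)$ be the subspace fixed by ${}^tU_n(\PP^\ell)$. The unipotent groups act here on the first factor only.

\begin{thmA}
Let $\pi$ be a representation of $G_n$ of Langlands' type, for instance a generic one, and let $m=n-1\geq 1$.
\begin{enumerate}
\item The space $V(\pi,\sigma)$ is a free $Z^+$-module of rank one. Its generator $W_{\pi,\sigma}^{ess}$, which is unique up to a scalar, can be normalised so that
$$I(W_{\pi,\sigma}^{ess},W^0(z),s)=q^{-ds}L(\pi,\tau(z),s)$$
whenever $\tau(z)$ is of Langlands' type. The integer $d$ depends only on $\sigma$.
\item Put
$$\delta_i(\ell)=\frac{\ell m_i+a(\tau^\vee,\rho_i)-a(\pi,\rho_i)}{t_i}.$$
For $P\in Z^+$, the vector $P\cdot W_{\pi,\sigma}^{ess}$ lies in $V(\pi,\sigma,\ell)$ if and only if $\deg_{x_i}P\leq\delta_i(\ell)$ for all $i$. Hence $V(\pi,\sigma,\ell)=0$ if some $\delta_i(\ell)$ is negative, and otherwise
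\begin{equation}\label{dimension}
\dim V(\pi,\sigma,\ell)=\prod_i\binom{\delta_i(\ell)+k_i}{k_i},
\end{equation}
with one factor for each distinct $\rho_i$.
\end{enumerate}
\end{thmA}

When all the $\rho_i$ are the trivial character, these are the first two classical statements. The analogue of the third is Formula (\ref{formulasigma}) below.

Our second result allows segments of any length in $\pi'$, and any $m<n$. A \emph{shape} is a pair $(\rho,c)$, where $c(1)\geq\dots\geq c(k)$ are positive integers. Given $\pi'$ of Langlands' type, we label the term $\nu^{1-j}\kappa$ of each of its segments $[\nu^{1-l}\kappa,\dots,\kappa]$ by the integer $j$. We say that $\pi'$ has shape $(\rho,c)$ if, for some $z$, its labelled terms are the pairs $(\rho_i(z),c(i))$, counted with multiplicity. Every $\pi'$ has a shape, and it keeps this shape when its segments are twisted independently by unramified characters.

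For $\pi=\D_1\times\dots\times\D_r$, with $\D_\alpha$ a segment of length $l_\alpha$, we put
\begin{equation}\label{defF}
\cF_{\pi,c}=\prod_{\substack{i<j,\ \rho_i=\rho_j\\ c(i)=c(j)}}\Big(1-q^{-t_i}\frac{x_i}{x_j}\Big)\ \prod_{i=1}^k\ \prod_{l_\alpha\geq c(i)}L(\D_\alpha,\rho_i(z),0).
\end{equation}
Each $L$-factor here is either $1$ or a geometric series in $x_i$. In Section \ref{transform} we define a $\lambda$-valued function $\varphi$ on $G_m$, supported on a single double coset $N_myJ$, and commuting Hecke operators $X_1,\dots,X_k$. They do not depend on $\pi$. We write $\cF_{\pi,c}(X)$ for the series obtained by substituting $X_i$ for $x_i$. The sum defining $\cF_{\pi,c}(X)\varphi$ is finite at each point.

\begin{thmB}
Let $\pi$ be a representation of $G_n$ of Langlands' type, and $(\rho,c)$ a shape with $m<n$. There is a $J$-fixed vector $W_{\pi,c}^{ess}$ in $W(\pi,\theta)\otimes\lambda$ such that
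\begin{equation}\label{formula}
W_{\pi,c}^{ess}\begin{pmatrix}g&\\&I_{n-m}\end{pmatrix}=\nu(g)^{(n-m)/2}\,\big(\cF_{\pi,c}(X)\varphi\big)(g)\qquad(g\in G_m).
\end{equation}
For every $\pi'$ of Langlands' type and of shape $(\rho,c)$, one has
$$I(W_{\pi,c}^{ess},W_{\pi'},s)=q^{-v(y)s}L(\pi,\pi',s),$$
where $W_{\pi'}\in W(\pi',\theta^{-1})\otimes\lambda^\vee$ is the explicit Jacquet integral (\ref{testW}).
\end{thmB}

Taking one coordinate of each function and translating by $y$ gives scalar Whittaker functions whose integral is exactly $L(\pi,\pi',s)$ (Corollary \ref{scalar}).

To our knowledge, explicit test vectors for two ramified representations have appeared only for special classes of pairs. Kim \cite{Ki} treats most pairs on $G_2\times G_2$. Kurinczuk and Matringe \cite{KM} treat cuspidal pairs by means of types; see also Groutides \cite{G}. Booker, Krishnamurthy and Lee \cite{BKL} average the newform over a unipotent group and obtain the $L$-factor up to a polynomial. The work closest to Theorem B is that of Karameris \cite{Ka}, on Iwahori-spherical pairs with compatible parahoric subgroups. We do not treat the case $m=n$, except for the pairs covered by Proposition \ref{cauchy}.

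\begin{rem*}
The existence proof in \cite{JPS} combines two elements of an ideal of zeta integrals. One comes from compactly supported functions, and the other from the functional equation. As explained in \cite{M}, these two are not enough when $n\geq3$. Our proof of Theorem B alternates the two operations, removing one factor of $\pi$ or of $\tau$ at a time. This yields an element of the ideal for every Young diagram (Proposition \ref{staircase}), and these elements do suffice. For the existence part of Theorem A we use Jacquet's argument from \cite{J}. The main work there is to read the support of a Whittaker function on its spectral transform (Corollary \ref{support}).
\end{rem*}

\section{Preliminaries}

We collect here the known results that we use. Representations are smooth and complex, and cuspidal and generic representations are irreducible. We put $T=q^{-s}$, and $\eta$ denotes the row $(0,\dots,0,1)$.

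\subsection{Segments and local factors}\label{factors}

For $\kappa$ cuspidal, $\re(\kappa)$ is the real number $e$ such that $\nu^{-e}\kappa$ is unitary. The segment $[\nu^{1-l}\kappa,\dots,\kappa]$, of length $l$ and with end $\kappa$, is the irreducible quotient of $\nu^{1-l}\kappa\times\dots\times\kappa$. A product of segments $\pi=\D_1\times\dots\times\D_r$ has a unique Whittaker functional up to scalars, hence a Whittaker model $W(\pi,\theta)$.

We say that $\pi$ is of Langlands' type if no $\D_\alpha$ precedes a later segment, in the sense of \cite{Z}. Its isomorphism class then depends only on the multiset of its segments. We may therefore order them so that the real parts of their ends are nonincreasing, or so that those of their beginnings are. For such a representation of $G_n$, the map $\pi\to W(\pi,\theta)$ is injective, and a function in $W(\pi,\theta)$ is determined by its restriction to $G_{n-1}$ (\cite{JS}).

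Put $\pi^\iota(g)=\pi({}^tg^{-1})$, so that $\pi^\iota\simeq\D_r^\vee\times\dots\times\D_1^\vee$. The space $W(\pi^\iota,\theta^{-1})$ consists of the functions $\widetilde W(g)=W(w_n{}^tg^{-1})$, where $w_n$ is the antidiagonal permutation matrix.

Let $\pi$ and $\pi'$ be products of segments on $G_n$ and $G_m$. For $W\in W(\pi,\theta)$, $W'\in W(\pi',\theta^{-1})$ and $m<n$, we set
$$I(W,W',s)=\int_{N_m\backslash G_m}W(g)W'(g)\nu(g)^{s-(n-m)/2}dg.$$
For $m>n$ the roles are exchanged. For $m=n$ one inserts a factor $\Phi(\eta g)$ with $\Phi\in C_c^\infty(F^n)$. For functions with values in dual spaces, the product is replaced by the pairing. The following facts are in \cite{JPS2} (2.7, 3.1, 8.1, 8.2 and 9.4).

\begin{itemize}
\item[(L1)] The integrals are Laurent series in $T$, and they span $L(\pi,\pi',s)\C[T^{\pm1}]$.
\item[(L2)] Up to a sign, $\gamma(\pi,\pi',s)I(W,W',s)$ is the integral at $1-s$ attached to $\widetilde W$ and $\widetilde W'$, and to $\widehat\Phi$ if $m=n$. When $|n-m|\geq2$, the function on the larger group must first be translated by a Weyl element and integrated over a lower unipotent block. One has
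$$\gamma(\pi,\pi',s)=C\,T^{a(\pi,\pi')}\,L(\pi^\iota,\pi'^\iota,1-s)/L(\pi,\pi',s),\qquad C\in\C^*.$$
\item[(L3)] The factor $\gamma$ is multiplicative in each variable for parabolic induction, and $L^{-1}$ divides the corresponding product. For two representations of Langlands' type, $L$ is the product of the factors of the pairs of segments.
\item[(L4)] For segments of lengths $l,l'$ and ends $\kappa,\kappa'$, the $L$-factor is $\prod_{j=1}^{\min(l,l')}L(\kappa,\nu^{1-j}\kappa',s)$. The poles of $L(\kappa,\kappa',s)$ are simple, and they are the $s$ such that $\nu^s\kappa'\simeq\kappa^\vee$.
\end{itemize}

\subsection{Whittaker functions in families}\label{families}

We fix $\rho$ as in the introduction, and write $G$, $K$, $N$ for $G_m$, $K_m$, $N_m$. Put $R=\C[z_1^{\pm1},\dots,z_k^{\pm1}]$ and $A=\C[x_1^{\pm1},\dots,x_k^{\pm1}]$. Let $M$ be the group of matrices $diag(h_k,\dots,h_1)$ with $h_i\in G_{m_i}$. Let $U$ and $\overline U$ be the corresponding upper and lower unipotent radicals, and $\overline P=M\overline U$. We realise $\tau(z)$ as the representation normalised-induced from the representation $\rho_M(z)=\rho_k(z)\otimes\dots\otimes\rho_1(z)$ of $\overline P$.

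A section $f_z\in\tau(z)$ is \emph{flat} if its restriction to $K$ does not depend on $z$. It is \emph{polynomial} if it is an $R$-linear combination of flat sections. Let $\Lambda$ be a nonzero $\theta^{-1}$-Whittaker functional on $\rho_M$. For $f$ polynomial, the Jacquet integral
$$W_f(z,g)=\int_U\Lambda(f_z(ug))\theta(u)du$$
stabilises on large compact subgroups, uniformly in $z$ (\cite{CS}). Thus $W_f(\cdot,g)\in R$, and it is homogeneous of degree $v(g)$ when $f$ is flat. The $W_f$ form an $R[G]$-module $\cW(\rho)$, whose evaluation at $z$ is $W(\tau(z),\theta^{-1})$.

We put
$$D_{ij}=L(\rho_i(z),\rho_j(z)^\vee,1)^{-1}.$$
It equals $1-q^{-t_i}x_i/x_j$ if $\rho_i=\rho_j$, and $1$ otherwise. It vanishes exactly when $\rho_j(z)\simeq\nu\rho_i(z)$. When we reorder $\rho$, each $\rho_i$ keeps its index and its variable $z_i$.

Suppose that $j$ comes immediately after $i$, and let $\mathcal M$ be the standard intertwining operator exchanging them. Then $L(\rho_i(z),\rho_j(z)^\vee,0)^{-1}\mathcal M$ preserves polynomial sections, and
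\begin{equation}\label{shahidi}
W_f=C\,\gamma(\rho_i(z),\rho_j(z)^\vee,0)\,W_{\mathcal Mf}
\end{equation}
with $C\in\C^*$ independent of $z$ (\cite{Sh}, \cite[I.6]{MW}; see also \cite{HL} in positive characteristic).

\begin{LM}\label{reorder}
Let $\rho'$ and $\rho''$ be two orderings of $\rho$. Let $D$ be the product of the $D_{ij}$ over the pairs such that $i$ is before $j$ in $\rho''$ and after $j$ in $\rho'$. Then $D\,\cW(\rho')\subset\cW(\rho'')$.
\end{LM}
\begin{proof}
For an adjacent transposition, insert in (\ref{shahidi}) the expression of $\gamma$ given in (L2). The general case follows by taking a reduced decomposition.
\end{proof}

\subsection{Types}\label{types}

We use three results of the theory of types.

\begin{itemize}
\item[(T1)] (\cite[Chapter 6]{BK1}.) Each $\rho_i$ contains exactly once a maximal simple type $(J_i,\lambda_i)$, and only the unramified twists of $\rho_i$ contain it. We take its hereditary order inside the ring of integral matrices. Then $\sigma_i=\Ind_{J_i}^{K_{m_i}}\lambda_i$ is irreducible, and $(J_i,\lambda_i)$ is normalised by an integral matrix $\varpi_i$ with $v(\varpi_i)=t_i$.
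\item[(T2)] (\cite{BK3}, \cite{SS}, \cite[\S\S7--8]{BK2}.) The product $(J_M,\lambda_M)$ of these types has a cover $(J,\lambda)$, which is a type for the component of $\tau$. By construction $J$ stabilises a direct sum of lattices taken in the chains of the blocks, so we may take $J\subset K$. For each parabolic subgroup $MU'$, the group $J$ has an Iwahori decomposition and $\lambda$ is trivial on $J\cap U'$. For each representation $V$ of $G$, the map of isotypic spaces $V^\lambda\to(V_{U'})^{\lambda_M}$ is bijective. Through this bijection, the Hecke algebra of $\lambda_M$ acts by elements of the Hecke algebra of $\lambda$, compatibly with the gradings by $v$.
\item[(T3)] (\cite[\S6]{SZ}; see also \cite[\S3]{CEG}.) There is an irreducible constituent $\sigma=\sigma_{max}(\lambda)$ of $\Ind_J^K\lambda$ which occurs exactly once in each $\tau(z)$, and which generates $\tau(z)$ when $\tau(z)$ is of Langlands' type.
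\end{itemize}
These properties are preserved by permuting the blocks, by complex conjugation and by $g\mapsto{}^tg^{-1}$.

Let $(H,\mu)$ be $(J,\lambda)$ or $(K,\sigma)$. A \emph{$\mu$-function} is a function $W$ from $G$ to the space of $\mu$ such that $W(ugh)=\theta(u)\mu(h)^{-1}W(g)$ for $u\in N$ and $h\in H$. We denote by $\cS_\mu$ the space of $\mu$-functions with compact support modulo $N$. If $m<n$ and $W\in W(\pi,\theta)\otimes\mu$ is fixed by $H$, then
$$W^\flat=\nu^{(m-n)/2}\,W|_G$$
is a $\mu$-function.

The \emph{slice} of degree $j$ of a function on $G$ is its restriction to the set $v(g)=j$, extended by zero. Put
$$G^+=\{g\in G:\ \eta g\in\OO^m\}.$$
The simple roots are bounded on the support of a smooth Whittaker function. So if such a function is supported in a central translate of $G^+$, its slices have compact support modulo $N$ and vanish for $j\ll0$. This applies to $W^\flat$.

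\section{Mirabolic restriction and Rankin--Selberg integrals in families}

The aim of this section is to show that $\cF_{\pi,c}$ belongs to the module of zeta integrals of $\pi$ against $\cW(\rho)$. The proof is by induction, and we must allow all values of $n$ and $m$.

\subsection{Removing a factor}

Let $\pi$ be a product of segments on $G_n$. Let $\cW$ be $\cW(\rho)$ or its image $\widetilde\cW(\rho)$ under $W\mapsto\widetilde W$. We denote by $\fa(\pi,\cW)\subset R((T))$ the $R[T^{\pm1}]$-module spanned by the Rankin--Selberg integrals of $\pi$ against $\cW$, and we write $\fa(\pi,\rho)$ for $\fa(\pi,\cW(\rho))$. If $n$ or $m$ is zero, the integrals are by convention the products $W(1)W'(1)$, and the module is $R[T^{\pm1}]$. We keep the same ring $R$ when we pass to a subsequence of $\rho$.

We will use several times the following remark.
\begin{itemize}
\item[$(*)$] If an element of $R((T))$ becomes a Laurent polynomial in $T$ at each point of a nonempty Zariski open subset of $(\C^*)^k$, then it belongs to $R[T^{\pm1}]$.
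\end{itemize}
Indeed, the open set is not covered by countably many hypersurfaces, so it has a point where none of the nonzero coefficients vanishes. By $(*)$, (L1) and (L3), the module $\fa(\pi,\rho)$ is contained in $\prod_iL(\pi,\rho_i(z),s)R[T^{\pm1}]$. In particular it consists of rational functions of $(z,T)$, and the same holds for $\widetilde\cW(\rho)$.

Part a) of the next lemma is a version in families of arguments in \cite[\S9]{JPS2} and \cite{CP}.

\begin{LM}\label{remove}
Let $\pi=\D_1\times\dots\times\D_r$.
\begin{itemize}
\item[a)] One has $\fa(\pi,(\rho_2,\dots,\rho_k))\subset\fa(\pi,\rho)$ and $\fa(\D_2\times\dots\times\D_r,\cW)\subset\fa(\pi,\cW)$.
\item[b)] One has $\prod_{i=1}^k\gamma(\D_r,\rho_i(z),s)^{-1}\cdot\fa(\D_1\times\dots\times\D_{r-1},\rho)\subset\fa(\pi,\rho)$.
\end{itemize}
\end{LM}
\begin{proof}
a) For $0\leq j\leq\min(n,m)$, let $\fa_j$ be the module spanned by the integrals
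\begin{equation}\label{Ij}
\int_{N_j\backslash G_j}W(g)W'(g)\Phi(\eta g)\nu(g)^{s+j-(n+m)/2}dg,
\end{equation}
with $W$ in the Whittaker model of $\pi$, $W'\in\cW$ and $\Phi\in C_c^\infty(F^j)$. For $j=0$ this means $W(1)W'(1)$.

If $j<n$, averaging the right translates of $W$ by $U_{j+1}(F)$ against a test function multiplies $W|_{G_j}$ by an arbitrary $\Phi(\eta g)$, and some $\Phi$ leaves $W|_{G_j}$ unchanged. The same is true of $W'$ if $j<m$. Hence $\Phi$ can be omitted unless $j=n=m$, and $\fa_{\min(n,m)}=\fa(\pi,\cW)$. Now let $j<\min(n,m)$. In the integral over $G_{j+1}$, take for $\Phi$ the characteristic function of $\eta K'$, where $K'$ is a small congruence subgroup fixing $W$ and $W'$. The integral reduces to the mirabolic subgroup, and becomes a nonzero multiple of (\ref{Ij}) without $\Phi$. Thus $\fa_j\subset\fa_{j+1}$, and every $\fa_j$ lies in $\fa(\pi,\cW)$.

Let $m'=m-m_1$, $W''\in\cW(\rho_2,\dots,\rho_k)$ and $\Phi\in C_c^\infty(F^{m'})$. There is $W'\in\cW(\rho)$ such that
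$$W'(g)=\nu(g)^{m_1/2}W''(g)\Phi(\eta g)\qquad(g\in G_{m'}).$$
To see this, induce in stages through the lower parabolic subgroup of type $(m',m_1)$. Take the section supported in the open cell whose value at $\left(\begin{smallmatrix}I&Y\\&I\end{smallmatrix}\right)$ is $\phi(Y)f''\otimes\xi$. Here $W_{f''}=W''$, the Whittaker functional of $\rho_1$ is $1$ on $\xi$, and $\phi$ is a test function. This section is polynomial, and its Jacquet integral at $g$ is $\nu(g)^{m_1/2}W''(g)\int\phi(Y)\theta((gY)_{m',1})dY$. This has the required form for a suitable $\phi$.

It follows that each integral (\ref{Ij}) for $\pi$ and $(\rho_2,\dots,\rho_k)$, with $j=\min(n,m')$, is an integral (\ref{Ij}) for $\pi$ and $\rho$. This gives the first inclusion. The second is proved in the same way, by inducing $\pi$ in stages.

b) We first check that the extra integration in (L2) does not change the module of integrals. Say $n>m$; the argument applies equally to $R$-valued functions when $m>n$. For $1\leq j\leq n-m-1$, put
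$$W(g,Y)=W\begin{pmatrix}g&&\\Y&I_j&\\&&I_{n-m-j}\end{pmatrix},$$
and let $Y_j$ be the last row of $Y$. Consider the unipotent matrices whose off-diagonal entries lie in the first $m$ rows of column $m+j+1$. Averaging the right translates of $W$ by these matrices against a test function $\phi$ multiplies $W(g,Y)$ by $\widehat\phi(Y_j)$. Taking $\phi$ concentrated near $0$ shows that $Y_j$ is bounded on the support, uniformly in $g$. So integrating over $Y_j$ amounts to taking a finite linear combination of right translates and setting $Y_j=0$. Conversely, taking $\widehat\phi$ concentrated near $0$ expresses the value at $Y_j=0$ as an integral over $Y_j$. The rows of $Y$ can thus be removed one at a time.

The functional equations at all points $z$ therefore give
$$\gamma(\pi,\tau(z),s)\,\fa(\pi,\rho)=\fa(\pi^\iota,\widetilde\cW(\rho))\big|_{s\mapsto1-s}.$$
The same holds for $\pi_1=\D_1\times\dots\times\D_{r-1}$. As $\pi^\iota\simeq\D_r^\vee\times\pi_1^\iota$, part a) shows that $\gamma(\pi_1,\tau(z),s)\fa(\pi_1,\rho)$ is contained in $\gamma(\pi,\tau(z),s)\fa(\pi,\rho)$. We conclude by (L3).
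\end{proof}

\subsection{Products of gamma factors}

\begin{prop}\label{staircase}
Let $S_1\subset\dots\subset S_r$ be final intervals of $\{1,\dots,k\}$, possibly empty. Then
$$\prod_{\alpha=1}^r\prod_{i\in S_\alpha}\gamma(\D_\alpha,\rho_i(z),s)^{-1}\in\fa(\D_1\times\dots\times\D_r,\rho).$$
\end{prop}
\begin{proof}
We use induction on $r+k$. If $r$ or $k$ is zero, the product is $1$ and the module is $R[T^{\pm1}]$. If $1\notin S_r$, then $\rho_1$ does not occur in the product, and we remove it by Lemma \ref{remove} a). Otherwise $S_r=\{1,\dots,k\}$, and we remove $\D_r$ by Lemma \ref{remove} b).
\end{proof}

Let $(\rho,c)$ be a shape, and let $D_c$ be the product of the $D_{ij}$ with $i<j$ and $c(i)=c(j)$. Viewing (\ref{defF}) as a function of $z$, we have
$$\cF_{\pi,c}(Tz)=D_c(z)\prod_i\prod_{l_\alpha\geq c(i)}L(\D_\alpha,\rho_i(z),s).$$

\begin{prop}\label{member}
If $\pi$ is of Langlands' type, then $\cF_{\pi,c}(Tz)$ belongs to $\fa(\pi,\rho)$.
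\end{prop}
\begin{proof}
It is enough to prove this after localising at each maximal ideal of $R[T^{\pm1}]$. Fix a point $(z^0,q^{-s_0})$. Let $\kappa_\alpha$ be the end of $\D_\alpha$, and put
$$e_i=\re(\nu^{s_0}\rho_i(z^0)),\qquad p_\alpha=-\re(\kappa_\alpha).$$
By (L4), the following hold at this point:
\begin{itemize}
\item[(i)] $L(\D_\alpha,\rho_i(z),s)$ is a unit of the local ring unless $e_i=p_\alpha$;
\item[(ii)] $L(\D_\alpha^\vee,\rho_i(z)^\vee,1-s)$ is a unit unless $e_i=p_\alpha+l_\alpha$;
\item[(iii)] $D_{ij}$ is a unit unless $e_j=e_i+1$.
\end{itemize}
The beginning of $\D_\alpha$ has real part $1-p_\alpha-l_\alpha$, so we may order the segments of $\pi$ with $p_\alpha+l_\alpha$ nondecreasing. Let $\rho'$ be the ordering of $\rho$ in which $e_i+c(i)$ is nonincreasing, ties being left in their original order. The sets
$$S_\alpha=\{i:\ e_i+c(i)\leq p_\alpha+l_\alpha\}$$
form an increasing sequence of final intervals for $\rho'$. Proposition \ref{staircase} for $\rho'$ and Lemma \ref{reorder} show that $\fa(\pi,\rho)$ contains
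$$\Gamma=\prod_{\substack{i<j\\ e_i+c(i)<e_j+c(j)}}D_{ij}\ \prod_\alpha\prod_{i\in S_\alpha}\gamma(\D_\alpha,\rho_i(z),s)^{-1}.$$
We claim that $\cF_{\pi,c}(Tz)/\Gamma$ is regular at our point.

If a factor $D_{ij}$ of $\Gamma$ is not a unit, then (iii) gives $c(i)<c(j)+1$. Since $c(i)\geq c(j)$, we get $c(i)=c(j)$, so this factor occurs in $D_c$.

If $i\in S_\alpha$, then $e_i<p_\alpha+l_\alpha$. By (ii), $\gamma(\D_\alpha,\rho_i(z),s)^{-1}$ is then $L(\D_\alpha,\rho_i(z),s)$ times a unit.

Finally, if a factor $L(\D_\alpha,\rho_i(z),s)$ of $\cF_{\pi,c}(Tz)$ is not a unit, then $c(i)\leq l_\alpha$ and, by (i), $e_i=p_\alpha$. Hence $i\in S_\alpha$, and this factor cancels against one of $\Gamma$.

So, up to a unit, the quotient is a product of factors $D_{ij}$ and of inverses of $L$-factors. This proves the claim and the proposition.
\end{proof}

\section{The essential Whittaker function of a shape}

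We now turn Proposition \ref{member} into a statement about vectors of $\pi$, and prove Theorem B.

\subsection{A spectral transform}\label{transform}

We regard the space of $\lambda$ as the subspace $\lambda_M$ of $\rho_M$. For $\xi$ in this space, let $f_\xi$ be the section of $\tau(z)$ supported on $\overline PJ$ such that $f_\xi(j)=\lambda(j)\xi$ for $j\in J$. It is flat because $J\subset K$. Let $E(z,g)\in\lambda^\vee$ be the linear form $\xi\mapsto W_{f_\xi}(z,g)$. For $W\in\cS_\lambda$ we put
$$\widehat W(z)=\int_{N\backslash G}\langle W(g),E(z,g)\rangle dg\in R.$$
The slice of degree $j$ of $W$ gives the homogeneous part of degree $j$ of $\widehat W$.

As $\rho_M^\vee$ is generic, there is a nonzero $\lambda_M$-function on $M$ supported on one double coset $(N\cap M)yJ_M$. Such functions are described explicitly in \cite{PS}. After a translation by the centre of $M$, we may assume that $\theta$ is trivial on $y(J\cap U)y^{-1}$. The function then extends uniquely to a $\lambda$-function $\varphi$ supported on $NyJ$.

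The next lemma is a form of the known description of the Gelfand--Graev representation (\cite{BH}, \cite{ChS}).

\begin{LM}\label{GG}
The transform $\widehat\varphi$ is a nonzero monomial of degree $v(y)$, and $W\mapsto\widehat W$ is a bijection from $\cS_\lambda$ onto $\widehat\varphi A$. There are commuting invertible Hecke operators $X_i$ on $\lambda$-functions, raising the degree of slices by $t_i$, such that $\widehat{X_iW}=x_i\widehat W$.
\end{LM}
\begin{proof}
By \cite[\S2]{BH}, the functions supported in the open set $N\overline P$ account for the whole Jacquet module along $\overline U$ of the compactly induced representation $ind_N^G\theta$. Thus the formula
$$W_M(h)=\delta_{\overline P}^{1/2}(h)\int_{\overline U}W(h\bar u)d\bar u$$
identifies this Jacquet module with $ind_{N\cap M}^M\theta$. By (T2), $W\mapsto W_M$ is a bijection from $\cS_\lambda$ to the analogous space for $(M,\lambda_M)$. Unfolding the Jacquet integral in its cone of convergence gives, up to a nonzero constant,
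$$\widehat W(z)=\int_{N\cap M\backslash M}\Lambda\big(\rho_M(z)(h)W_M(h)\big)dh.$$

If this vanishes for all $z$, then by (T1) the coordinates of $W_M$ are orthogonal to the Whittaker models of all generic representations of $M$. This forces $W_M=0$ (\cite[\S3]{JPS}), so the transform is injective.

The function $\varphi_M$ is supported on $(N\cap M)yJ_M$, where each $v(h_i)$ is constant. Hence $\widehat\varphi$ is a monomial. By multiplicity one, the $\lambda_i^\vee$-valued Whittaker function of $\rho_i$ is proportional to its product with any unramified character fixing $\rho_i$. So $v$ is constant modulo $t_i$ on its support, and the image of the transform lies in $\widehat\varphi A$.

Finally, the operator $W_M(h)\mapsto\rho_i(\varpi_i)^{-1}W_M(h\varpi_i^{-1})$ is an invertible Hecke operator on $M$, and it multiplies the transform by $x_i$. We take for $X_i$ the operator on $G$ which corresponds to it by (T2). This also gives surjectivity.
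\end{proof}

\begin{LM}\label{generate}
The functions $W_{f_\xi}$ generate the $R[G]$-module $\cW(\rho)$.
\end{LM}
\begin{proof}
The polynomial sections fixed by a given compact open subgroup form a finitely generated $R$-module. By Nakayama's lemma, it suffices to show that the $f_\xi$ generate $\tau(z)$ for each $z$.

Otherwise they are all orthogonal to a nonzero subrepresentation $V$ of $\tau(z)^\vee$, which is induced from $\rho_M(z)^\vee$. Evaluation at $1$ maps $V_{\overline U}$ onto $\rho_M(z)^\vee$. By (T2), there is a $\lambda^\vee$-isotypic $f'\in V$ such that $f'(1)$ is a nonzero vector of $\lambda_M^\vee$. Then
$$\langle f_\xi,f'\rangle=\int_U\langle f_\xi(u),f'(u)\rangle du=vol(J\cap U)\langle\xi,f'(1)\rangle$$
is nonzero for some $\xi$, which is a contradiction.
\end{proof}

\subsection{The formula and the test vectors}

\begin{thm}\label{existence}
Let $\pi$ be a representation of $G_n$ of Langlands' type, and $(\rho,c)$ a shape with $m<n$. There is a $J$-fixed vector $W_{\pi,c}^{ess}\in W(\pi,\theta)\otimes\lambda$ satisfying (\ref{formula}). It is unique if $m=n-1$. For all $z$,
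\begin{equation}\label{spectral}
I(W_{\pi,c}^{ess},E(z),s)=\widehat\varphi(Tz)\,\cF_{\pi,c}(Tz).
\end{equation}
\end{thm}
\begin{proof}
We extend the transform to the functions $W^\flat$ slice by slice, as a formal series. Then $I(W,E(z),s)=\widehat{W^\flat}(Tz)$ for every $J$-fixed $W\in W(\pi,\theta)\otimes\lambda$.

By Lemma \ref{generate} and a change of variable, $\fa(\pi,\rho)$ is spanned by the integrals $I(W_1,W_{f_\xi},s)$ with $W_1\in W(\pi,\theta)$. Such an integral equals $I(W,E(z),s)$, where $W$ is the average of $W_1\otimes\xi$ over $J$. Proposition \ref{member} therefore gives a finite sum
$$\widehat\varphi(Tz)\cF_{\pi,c}(Tz)=\sum_b r_b(z,T)\,\widehat{W_b^\flat}(Tz),\qquad r_b\in R[T^{\pm1}].$$
Consider the group of monomials generated by the $(Tz_i)^{t_i}$. By Lemma \ref{GG}, all the monomials of the left side and of the $\widehat{W_b^\flat}(Tz)$ lie in one coset of this group. The equality therefore remains true if we delete from each $r_b$ the monomials outside the group. We may thus suppose that $r_b=P_b(Tz)$ with $P_b\in A$.

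Hecke operators are finite sums of right translations composed with endomorphisms of the space of $\lambda$. So $\sum_bP_b(X)W_b^\flat=W^\flat$ for some $J$-fixed $W$, and this $W$ satisfies (\ref{spectral}). By the injectivity in Lemma \ref{GG}, $W^\flat$ and $\cF_{\pi,c}(X)\varphi$ have the same slices, which is (\ref{formula}). Uniqueness for $m=n-1$ follows from Section \ref{factors}.
\end{proof}

Let $\pi'$ be of Langlands' type and of shape $(\rho,c)$, and choose $z$ as in the definition. Put $e_i=\re(\rho_i(z))$. By permuting the coordinates of $z$, we arrange that $e_i\geq e_j$ whenever $i<j$, $\rho_i=\rho_j$ and $c(i)=c(j)$. Then $D_c(z)\neq0$, and we set
\begin{equation}\label{testW}
W_{\pi'}=\frac{E(z)}{\widehat\varphi(z)D_c(z)}.
\end{equation}
The next statement completes the proof of Theorem B.

\begin{cor}\label{test}
The function $W_{\pi'}$ belongs to $W(\pi',\theta^{-1})\otimes\lambda^\vee$, and
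$$I(W_{\pi,c}^{ess},W_{\pi'},s)=q^{-v(y)s}L(\pi,\pi',s).$$
\end{cor}
\begin{proof}
By (L3) and (L4), $L(\pi,\pi',s)=\prod_i\prod_{l_\alpha\geq c(i)}L(\D_\alpha,\rho_i(z),s)$. So the equality is (\ref{spectral}).

Order the segments of $\pi'$ so that the real parts of their ends are nonincreasing, and write out each segment from its beginning to its end. This gives an ordering $\rho''$ of $\rho$. The corresponding induced representation at $z$ has $\pi'$ as a quotient, so its Whittaker model is $W(\pi',\theta^{-1})$. By Lemma \ref{reorder}, it remains to check that $D_{ji}(z)\neq0$ when $i<j$ and $j$ is before $i$ in $\rho''$.

If $D_{ji}(z)=0$, then $e_i=e_j+1$, hence $e_i+c(i)>e_j+c(j)$. But $e_i+c(i)-1$ is the real part of the end of the segment containing the term of index $i$. So $i$ is before $j$ in $\rho''$, a contradiction.
\end{proof}

\begin{cor}\label{scalar}
Choose $\xi\in\lambda$ and $\xi^\vee\in\lambda^\vee$ with $\langle\xi,\xi^\vee\rangle=\nu(y)^{(m-n)/2}\dim\lambda$. Put $W(g)=\langle W_{\pi,c}^{ess}(gy),\xi^\vee\rangle$ and $W'(g)=\langle\xi,W_{\pi'}(gy)\rangle$. Then $I(W,W',s)=L(\pi,\pi',s)$.
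\end{cor}
\begin{proof}
The change of variable $g\mapsto gy^{-1}$ contributes $\nu(y)^{-s+(n-m)/2}$. Schur orthogonality on $J$ contributes $\langle\xi,\xi^\vee\rangle/\dim\lambda$.
\end{proof}

\section{Sphericity, levels and conductors of pairs}

In this section we construct $W^0$, and prove for it an analogue of the unramified computation on $G_m\times G_m$. We then deduce Theorem A.

\subsection{The normalised $\sigma$-spherical Whittaker function}\label{spherical}

By (T3), there is up to a scalar a unique nonzero $(\overline P\cap K)$-map $p:\sigma\to\rho_M$. For $\xi\in\sigma$, let $f^\sigma_\xi$ be the flat section given on $K$ by $g\mapsto p(\sigma(g)\xi)$. Let $E_\rho^\sigma(z,g)\in\sigma^\vee$ be the form $\xi\mapsto W_{f_\xi^\sigma}(z,g)$. We fix an invariant inner product on $\sigma$, and write $\pr_H$ for the projector onto the vectors fixed by $H\subset K$.

\begin{LM}\label{finite}
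The image of $p$ is $\sigma_M=\sigma_k\otimes\dots\otimes\sigma_1$, and $p\circ\pr_{U\cap K}\neq0$.
\end{LM}
\begin{proof}
Embedding $\sigma$ in $\tau$ and applying (T2), we see that $\pr_{U\cap K}$ and $\pr_{\overline U\cap K}$ are injective on $\sigma^\lambda$. Let $0\neq\xi\in\sigma^\lambda$, and put $\xi_1=\pr_{U\cap K}\xi$. By the Iwahori decomposition, the orthogonal projection of $\xi_1$ on $\sigma^\lambda$ is $\xi_2=\pr_{J\cap\overline U}\xi_1$. It is nonzero, since $(\xi_2,\xi)=(\xi_1,\xi)=\|\xi_1\|^2$. Therefore
$$\xi_3=\pr_{\overline U\cap K}\xi_1=\pr_{\overline U\cap K}\xi_2$$
is a nonzero $\lambda_M$-isotypic vector of $\sigma^{\overline U\cap K}$. Under $M\cap K$ it generates a multiple of the irreducible representation $\sigma_M\subset\rho_M$. So there is a $(\overline P\cap K)$-map $\sigma\to\sigma_M$ which is nonzero on $\xi_3$. By uniqueness it is a multiple of $p$, and $p(\xi_1)=p(\xi_3)\neq0$.
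\end{proof}

The ring $Z$ is a unique factorisation domain. It is the ring of invariants of $R$ under the finite group generated by the permutations preserving $\rho$ and the multiplications of $z_i$ by $t_i$-th roots of unity. For $z$ in a dense open set, $\tau(z)$ is irreducible, and it depends neither on the ordering nor on the choice of $z$ in its orbit. By multiplicity one, the ratios of the coordinates $E_\rho^\sigma(\cdot,g)(\xi)$ thus lie in the fraction field of $Z$, and do not depend on the ordering. These coordinates span a finitely generated $Z$-submodule of $R$. Hence we can write
$$E_\rho^\sigma(z,g)=B_\rho(z)\,W^0(z,g),$$
where $W^0$ is independent of the ordering, and its coordinates, for varying $g$ and $\xi$, lie in $Z$ and have no common factor. Their common zeros have codimension at least two, so $B_\rho\in R$. Factors of homogeneous Laurent polynomials are homogeneous, so $W^0(\cdot,g)$ is homogeneous of degree $v(g)-d$ for some integer $d$.

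So far $W^0$ is defined up to a unit of $Z$. To normalise it, let $G^-$ be the set of $g$ such that the first column of $g^{-1}$ is integral. It is the image of $G^+$ under $g\mapsto w_m{}^tg^{-1}$. Consider the union of the supports of the Whittaker functions of the vectors of $\sigma_i\subset\rho_i$. Let $d_i^+$ be the minimum of $v$ on its intersection with $G_{m_i}^+$, and $d_i^-$ the maximum of $v$ on its intersection with $G_{m_i}^-$. We write $\ord_{z_i}$ and $\deg_{z_i}$ for the lowest and highest exponent of $z_i$.

\begin{LM}\label{bounds}
One has $\ord_{z_1}E_\rho^\sigma(\cdot,g)\geq d_1^+$ for $g\in G^+$, and $\deg_{z_k}E_\rho^\sigma(\cdot,g)\leq d_k^-$ for $g\in G^-$.
\end{LM}
\begin{proof}
For $u\in U$, write $ug=\bar u\,diag(h_k,\dots,h_1)g_0$ with $\bar u\in\overline U$ and $g_0\in K$. By Lemma \ref{finite}, $\Lambda(f_\xi^\sigma(ug))$ is $\prod z_i^{v(h_i)}$ times a linear combination of products of Whittaker functions of the $\sigma_i$, evaluated at the $h_i$. The sets $G^\pm$ are left invariant under $N$ and right invariant under $K$. If $g\in G^+$, the last row of $\bar u\,diag(h_k,\dots,h_1)$ is integral and ends with $\eta h_1$, so $h_1\in G_{m_1}^+$. If $g\in G^-$, the first column of the inverse shows in the same way that $h_k\in G_{m_k}^-$.
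\end{proof}

Any index can be put first or last. So we can normalise $W^0$, up to a constant, by requiring
$$\min_{g\in G^+}\ord_{z_i}W^0(\cdot,g)=0\quad\text{for all }i.$$
In particular $W^0$ has coordinates in $Z^+$ on $G^+$. For the same reason the integers
$$b_i=\max_{g\in G^-}\deg_{z_i}W^0(\cdot,g)$$
are finite. Let $W^{0,\iota}$ be the normalised function attached to $(\rho_i^\vee)_i$, $\sigma^\iota$ and the opposite additive character. Writing $z^b=\prod z_i^{b_i}$, the definitions show that we may take
\begin{equation}\label{dual}
\widetilde{W^0}(z,g)=z^b\,W^{0,\iota}(z^{-1},g).
\end{equation}

\subsection{A Cauchy identity}

Let $\overline W{}^0(w,g)$ be the complex conjugate of $W^0(\bar w,g)$. Through the inner product, it is a $\sigma$-function. For generic $w$, its coordinates are Whittaker functions of $\rho_1^\vee(w)\times\dots\times\rho_k^\vee(w)$.

The next result contains the Jacquet--Shalika formula for unramified pairs, and its case $k=1$ is close to the result of \cite{KM}. The idea of determining an integral from its lowest term and its functional equation is also used in \cite{Ka}.

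\begin{prop}\label{cauchy}
One has $b_i=a(\tau^\vee,\rho_i)$ for all $i$, and there is $C\neq0$ such that
$$\int_{N\backslash G^+}\langle\overline W{}^0(w,g),W^0(z,g)\rangle T^{v(g)}dg=C\,T^d\prod_{\rho_i=\rho_j}\big(1-(z_iw_jT)^{t_i}\big)^{-1}.$$
\end{prop}
\begin{proof}
\emph{Step 1.} Put $a_i=a(\tau^\vee,\rho_i)=\sum_ja(\rho_i,\rho_j^\vee)$. For generic $(z,w)$, the left side is a sum of Rankin--Selberg integrals with $\Phi$ the characteristic function of $\OO^m$, and the product on the right is the $L$-factor. By $(*)$, the left side is this product times $T^dQ(Tz,w)$, for a Laurent polynomial $Q$. The normalisation of $W^0$ shows that $Q$ is a polynomial. It is nonzero, by positivity at $w=\bar z$.

Let $Q^\iota$ be the polynomial obtained in the same way from $W^{0,\iota}$. As $\widehat\Phi=\Phi$, the functional equation and (\ref{dual}) give
\begin{equation}\label{FEQ}
Q(z,w)=C'\,(zw)^{b-a}\,Q^\iota(q^{-1}z^{-1},w^{-1}),\qquad C'\in\C^*.
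\end{equation}
If $b_i\leq a_i$ for all $i$, then all exponents on the right are nonpositive. This forces $b=a$ and $Q$ constant. It is therefore enough to prove these inequalities.

\emph{Step 2: the case $k=1$.} Here $W^0(z,g)=z^{v(g)-d}W^0(1,g)$, with $d=d_1^+$, and $b_1=d_1^--d_1^+$. Composing with a nonzero $J$-map $\sigma\to\lambda$ embeds $\cS_\sigma$ in $\cS_\lambda$, because $\sigma$ is irreducible. By Lemma \ref{GG}, the slices of a given degree in $\cS_\sigma$ thus form a space of dimension at most one. Hence each nonzero slice of $W^0(1,\cdot)$ is supported on a single double coset $NgK$, which is contained in $G^+$ or disjoint from it.

Suppose that the slice of degree $j$ is nonzero on $G^+$. Since $\sigma$ is generated by $\lambda$, the Whittaker function of some $\xi\in\lambda\subset\rho_1$ is nonzero at some $g\in G^+$ with $v(g)=j$. The Whittaker function of $\rho_1(\varpi_1)^{-1}\xi\in\lambda$ is then nonzero at $g\varpi_1$, which lies in $G^+$ and has $v(g\varpi_1)=j+t_1$. So the nonzero slices which lie in $G^+$ are exactly those of degree $j\in d+t_1\N$.

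The integral is therefore $\sum_jn_j(zw)^{j-d}T^j$, summed over these $j$, where $n_j$ is the squared $L^2$-norm of the slice. The sequence $n_j$ is periodic, since the central character is unitary. It is eventually constant, since $Q$ is a polynomial. So it is constant, and $Q$ is constant. The same holds for $Q^\iota$, and (\ref{FEQ}) gives $b_1=a_1$. Applying this to each $\rho_i$ separately, we obtain
\begin{equation}\label{cuspidal}
d_i^--d_i^+=a(\rho_i,\rho_i^\vee).
\end{equation}

\emph{Step 3: the general case.} Since the ordering is arbitrary, it suffices to show that $b_1\leq a_1$. Orders and degrees are now taken in $z_1$. Let $\rho'=(\rho_2,\dots,\rho_k,\rho_1)$. Lemma \ref{bounds} gives
\begin{equation}\label{ineq1}
\ord B_\rho\geq d_1^+,\qquad \deg B_{\rho'}+b_1\leq d_1^-.
\end{equation}

The intertwining operator from the ordering $\rho$ to the ordering $\rho'$ sends the sections $f_\xi^\sigma$ to $\beta(z)$ times the analogous sections, for a rational function $\beta$. We claim that $\ord\beta=0$. Up to a permutation matrix, the operator is given for small $|z_1|$ by the integral $\int_{U'}f(ug)du$, where $U'\subset U$ is the upper unipotent radical of type $(m-m_1,m_1)$. Write $u\in U'$ as $\bar u\,diag(h_k,\dots,h_1)g_0$, with $\bar u\in\overline U$ and $g_0\in K$. The maximal minors of its first $m-m_1$ rows show that $v(h_1)\geq0$, with equality exactly when $u\in K$. So for $g\in K$, the integral of $f_\xi^\sigma$ is a power series in $z_1$. Its constant term is $vol(U'\cap K)\,p(\pr_{U'\cap K}\sigma(g)\xi)$, which is not identically zero by Lemma \ref{finite}. This proves the claim.

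By (\ref{shahidi}), $B_\rho$ is a nonzero constant times $\beta\,B_{\rho'}\prod_{j>1}\gamma(\rho_1(z),\rho_j(z)^\vee,0)$. The order of the $j$-th gamma factor is $a(\rho_1,\rho_j^\vee)$ if $\rho_j\neq\rho_1$, and $a(\rho_1,\rho_j^\vee)+t_1$ if $\rho_j=\rho_1$. Therefore
\begin{equation}\label{ineq2}
\ord B_{\rho'}=\ord B_\rho-\sum_{j>1}a(\rho_1,\rho_j^\vee)-t_1(k_1-1).
\end{equation}

Now let $j>1$ with $\rho_j=\rho_1$, and let $z$ be a general point of a component of the hypersurface $D_{j1}=0$. The only linked pair at $z$ is $\rho_j(z)$, $\rho_1(z)\simeq\nu\rho_j(z)$. The Whittaker model for the ordering $\rho'$ is then that of the irreducible product of $[\rho_j(z),\nu\rho_j(z)]$ with the remaining factors. This is a proper submodule of the product of all the $\rho_i(z)$ in Langlands' order, so it does not contain $\sigma$, by (T3). Hence $B_{\rho'}(z)=0$. It follows that $B_{\rho'}$ is divisible by these $k_1-1$ factors $D_{j1}$, and so
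\begin{equation}\label{ineq3}
\deg B_{\rho'}\geq\ord B_{\rho'}+t_1(k_1-1).
\end{equation}
Combining (\ref{ineq1}), (\ref{ineq2}) and (\ref{ineq3}), and then using (\ref{cuspidal}), we get
$$b_1\leq d_1^--d_1^++\sum_{j>1}a(\rho_1,\rho_j^\vee)=a_1.\qedhere$$
\end{proof}

\begin{cor}\label{support}
The map $W\mapsto\int_{N\backslash G}\langle W(g),W^0(z,g)\rangle dg$ is a bijection from $\cS_\sigma$ to $Z$. For every integer $\ell$, the functions supported in $\varpi^{-\ell}G^+$ correspond to $\prod_iz_i^{-\ell m_i}\cdot Z^+$.
\end{cor}
\begin{proof}
Let $W_1\in\cS_\lambda$ be the composition of $W$ with a nonzero $J$-map $\sigma\to\lambda$. Averaging over $K$ and using multiplicity one shows that $\widehat{W_1}$ is a constant multiple of $\int\langle W,E_\rho^\sigma\rangle$. So the map is injective, by Lemma \ref{GG}.

Functions supported in $G^+$ are sent into $Z^+$. Among them are the slices of the restriction of $\overline W{}^0(w,\cdot)$ to $G^+$, for any $w$. By Proposition \ref{cauchy}, their images are, up to $C$, the homogeneous parts of $\prod_{\rho_i=\rho_j}(1-x_iw_j^{t_j})^{-1}$. By Cauchy's expansion in Schur polynomials, these span $Z^+$ as $w$ varies. This settles the case $\ell=0$. The rest follows by central translation, since $W^0(z,\varpi g)$ is a nonzero constant times $\prod z_i^{m_i}\,W^0(z,g)$.
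\end{proof}

We denote by $\varphi_\sigma$ the element of $\cS_\sigma$ which corresponds to $1$. It is a multiple of the lowest nonzero slice of the restriction of $\overline W{}^0$ to $G^+$.

\subsection{Newforms and oldforms}

Let $m=n-1$, let $\pi$ be of Langlands' type, and put $\mathcal V=(W(\pi,\theta)\otimes\sigma)^K$. We identify $Z$ with the centre of the component of $\tau^\vee$, so that $P$ acts on $\tau(z)^\vee$ by $P(z)$. It then acts on $\mathcal V$, through the representation $\nu^{-1/2}\pi|_G$. We put $L_\pi(z)=\prod_iL(\pi,\rho_i(z),0)$. This is a power series in the $x_i$, whose inverse is an element of $Z^+$ with constant term $1$.

\begin{proof}[Proof of Theorem A]
By (L1), (L3) and $(*)$, for each $W\in\mathcal V$ there is $P_W\in Z$ such that
$$I(W,W^0(z),s)=T^d\,P_W(Tz)\,L_\pi(Tz).$$
The homogeneous parts of $P_WL_\pi$ are the images of the slices of $W^\flat$ under the map of Corollary \ref{support}. So $W\mapsto P_W$ is injective. It is $Z$-linear, because for generic $z$ the value of $I/L$ at $s=0$ is a $G$-invariant pairing between $\nu^{-1/2}\pi$ and $\tau(z)$.

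To see that it is surjective, we argue as in \cite{J}. Any maximal ideal of $Z$ is given by a point $z$ such that $\tau(z)$ is of Langlands' type. Then $E_\rho^\sigma(z)\neq0$, so by (T3) the coordinates of $W^0(z)$ lie in $W(\tau(z),\theta^{-1})$ and generate it. Moreover $L(\pi,\tau(z),s)=L_\pi(Tz)$. The invariant pairing given by $I/L$ at $s=0$ is nonzero by (L1), so it is nonzero on $\pi\times\sigma$. Thus $P_W(z)\neq0$ for some $W\in\mathcal V$. The ideal formed by the $P_W$ is therefore $Z$.

We define $W_{\pi,\sigma}^{ess}$ by $P_W=1$. Then $W=P_W\cdot W_{\pi,\sigma}^{ess}$ for all $W\in\mathcal V$, and
\begin{equation}\label{formulasigma}
W_{\pi,\sigma}^{ess}\begin{pmatrix}g&\\&1\end{pmatrix}=\nu(g)^{1/2}\,(L_\pi\cdot\varphi_\sigma)(g).
\end{equation}

Right translation by $\left(\begin{smallmatrix}I&u\\&1\end{smallmatrix}\right)$ multiplies $W^\flat(g)$ by $\theta(\eta gu)$, and $W^\flat$ determines $W$. So $W$ is fixed by $U_n(\PP^\ell)$ if and only if $W^\flat$ is supported in $\varpi^{-\ell}G^+$. By Corollary \ref{support}, and because $L_\pi$ is an invertible power series, this is equivalent to
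\begin{equation}\label{order}
\ord_{z_i}P_W\geq-\ell m_i\quad\text{for all }i.
\end{equation}
For $\ell=0$ we get $V(\pi,\sigma)=Z^+\cdot W_{\pi,\sigma}^{ess}$. The units of $Z^+$ are the nonzero constants, so the first part is proved.

Next, $W$ is fixed by ${}^tU_n(\PP^\ell)$ if and only if $\widetilde W$ is fixed by $U_n(\PP^\ell)$. Applying what precedes to $\pi^\iota$ and $\sigma^\iota$, this means that $P_{\widetilde W}$ satisfies (\ref{order}). By (L2), (L3), (\ref{dual}) and Proposition \ref{cauchy}, there is $C\in\C^*$ such that
$$P_{\widetilde W}(q^{-1}z^{-1})=C\prod_iz_i^{\,a(\pi,\rho_i)-a(\tau^\vee,\rho_i)}\,P_W(z).$$
The condition is therefore
$$\deg_{z_i}P_W\leq\ell m_i+a(\tau^\vee,\rho_i)-a(\pi,\rho_i)=t_i\,\delta_i(\ell)\quad\text{for all }i.$$
Each $\delta_i(\ell)$ is an integer, because the central character and the $\epsilon$-factors of $\rho_i(z)$ depend only on $x_i$. Finally, the symmetric polynomials in $k_i$ variables of degree at most $\delta\geq0$ in each variable form a space of dimension $\binom{\delta+k_i}{k_i}$. This gives (\ref{dimension}).
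\end{proof}

When $\sigma$ is trivial, $\varphi_\sigma$ is supported on $NK$, and Shintani's formula turns (\ref{formulasigma}) into the formula of \cite{M} and \cite{Mi}. We end by stating how conductors of pairs are read from levels.

\begin{cor}
Let $\pi$ be a generic representation of $G_n$.
\begin{itemize}
\item[a)] The smallest $\ell\geq0$ with $V(\pi,\sigma,\ell)\neq0$ is the smallest $\ell\geq0$ such that $\ell m_i\geq a(\pi,\rho_i)-a(\tau^\vee,\rho_i)$ for all $i$, and this space contains $W_{\pi,\sigma}^{ess}$.
\item[b)] If $\tau=\rho_1$ is a unitary cuspidal representation of $G_{n-1}$, then
$$\dim V(\pi,\sigma,\ell)=\max\Big(0,\ 1+\frac{(n-1)\ell+a(\tau^\vee,\tau)-a(\pi,\tau)}{t_1}\Big).$$
\item[c)] Let $\rho_1$ be any unitary cuspidal representation of $G_{m_1}$ with $m_1<n$, and complete it to a sequence $\rho$ with $m=n-1$. Put $P=\sum_{\rho_i=\rho_1}x_i$, and take $\ell$ with $V(\pi,\sigma,\ell)\neq0$. If $j$ is the largest integer such that $P^j\cdot W_{\pi,\sigma}^{ess}\in V(\pi,\sigma,\ell)$, then
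$$a(\pi,\rho_1)=\ell m_1+a(\tau^\vee,\rho_1)-t_1j.$$
\end{itemize}
\end{cor}
\begin{proof}
All three statements follow from the second part of Theorem A. In c), one has $j=\delta_1(\ell)$.
\end{proof}

\begin{thebibliography}{JPS2}
\bibitem[BKL]{BKL} A. Booker, M. Krishnamurthy, M. Lee, \emph{Test vectors for Rankin--Selberg $L$-functions}, J. Number Theory 209 (2020), 37--48.
\bibitem[BH]{BH} C. Bushnell, G. Henniart, \emph{Generalized Whittaker models and the Bernstein center}, Amer. J. Math. 125 (2003), 513--547.
\bibitem[BK1]{BK1} C. Bushnell, P. Kutzko, \emph{The admissible dual of $GL(N)$ via compact open subgroups}, Ann. of Math. Studies 129, 1993.
\bibitem[BK2]{BK2} C. Bushnell, P. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998), 582--634.
\bibitem[BK3]{BK3} C. Bushnell, P. Kutzko, \emph{Semisimple types in $GL_n$}, Compositio Math. 119 (1999), 53--97.
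\bibitem[CEG]{CEG} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v{s}k\=unas, S. W. Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Cambridge J. Math. 4 (2016), 197--287.
\bibitem[C]{C} W. Casselman, \emph{On some results of Atkin and Lehner}, Math. Ann. 201 (1973), 301--314.
\bibitem[CS]{CS} W. Casselman, J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. 41 (1980), 207--231.
\bibitem[ChS]{ChS} K. Y. Chan, G. Savin, \emph{Bernstein--Zelevinsky derivatives: a Hecke algebra approach}, Int. Math. Res. Not. (2019), 731--760.
\bibitem[CP]{CP} J. Cogdell, I. Piatetski-Shapiro, \emph{Derivatives and $L$-functions for $GL_n$}, Progr. Math. 323 (2017), 115--173.
\bibitem[G]{G} A. Groutides, \emph{Local newforms, Pa\v{s}k\=unas--Stevens Whittaker functions, and explicit test vectors for $GL(n)\times GL(n)$}, arXiv:2610.08633.
\bibitem[HL]{HL} G. Henniart, L. Lomel\'i, \emph{Uniqueness of Rankin--Selberg products}, J. Number Theory 133 (2013), 4024--4035.
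\bibitem[J]{J} H. Jacquet, \emph{A correction to Conducteur des repr\'esentations du groupe lin\'eaire}, Pacific J. Math. 260 (2012), 515--525.
\bibitem[JPS]{JPS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981), 199--214.
\bibitem[JPS2]{JPS2} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983), 367--464.
\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{The Whittaker models of induced representations}, Pacific J. Math. 109 (1983), 107--120.
\bibitem[Ka]{Ka} M. Karameris, \emph{Parahoric spherical Whittaker functions}, arXiv:2610.40021.
\bibitem[Ki]{Ki} K.-M. Kim, \emph{Test vectors of Rankin--Selberg convolutions for general linear groups}, Ph.D. thesis, Ohio State University, 2010.
\bibitem[KM]{KM} R. Kurinczuk, N. Matringe, \emph{Test vectors for local cuspidal Rankin--Selberg integrals}, Nagoya Math. J. 233 (2019), 170--192.
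\bibitem[M]{M} N. Matringe, \emph{Essential Whittaker functions for $GL(n)$}, Doc. Math. 18 (2013), 1191--1214.
\bibitem[Mi]{Mi} M. Miyauchi, \emph{Whittaker functions associated to newforms for $GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014), 17--24.
\bibitem[MW]{MW} C. M{\oe}glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 605--674.
\bibitem[PS]{PS} V. Pa\v{s}k\=unas, S. Stevens, \emph{On the realization of maximal simple types and epsilon factors of pairs}, Amer. J. Math. 130 (2008), 1211--1261.
\bibitem[R]{R} M. Reeder, \emph{Old forms on $GL_n$}, Amer. J. Math. 113 (1991), 911--930.
\bibitem[SZ]{SZ} P. Schneider, E.-W. Zink, \emph{$K$-types for the tempered components of a $p$-adic general linear group}, J. Reine Angew. Math. 517 (1999), 161--208.
\bibitem[SS]{SS} V. S\'echerre, S. Stevens, \emph{Smooth representations of $GL_m(D)$ VI: semisimple types}, Int. Math. Res. Not. (2012), 2994--3039.
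\bibitem[Sh]{Sh} F. Shahidi, \emph{Fourier transforms of intertwining operators and Plancherel measures for $GL(n)$}, Amer. J. Math. 106 (1984), 67--111.
\bibitem[Z]{Z} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980), 165--210.
\end{thebibliography}

\end{document}
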